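\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}\partial}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title{Curvature Rigidity of $\CP^2\#\CP^2$-Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-negatively curved metrics on bundles with fibre $\CP^2\#\CP^2$, structure group a $2$-torus and arbitrary closed base. The natural metrics on these bundles admit a submetry onto a flat rectangle. We show that this structure survives every deformation through metrics of non-negative sectional curvature, with no symmetry assumption on the deformation. Consequently, in each dimension $n\geq6$, $n\neq7$, there are closed simply connected manifolds of infinitely many rational homotopy types whose space of non-negatively curved metrics has a component with two properties. It is disjoint from the closure of the positively curved metrics, and none of its members has $\Ric_{n-3}>0$ at even one point.
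\end{abstract}

\tableofcontents

\section{Preliminaries}

\subsection{Introduction}

This paper concerns the passage from non-negative to positive sectional curvature on simply connected manifolds. A standard route to positive curvature starts from a Riemannian submersion and removes the remaining flat planes by a deformation. Agricola, Dileo and Stecker \cite{ADS} follow it for $3$-$(\alpha,\delta)$-Sasaki manifolds, where shrinking the fibres yields strongly positive curvature in the sense of Thorpe, under suitable hypotheses on the base. In 2026 deformation methods have gone much further. Brendle and Hung \cite{BH} found positive curvature on $S^2\times S^2$, and metrics on $S^2\times S^3$, $S^3\times S^3$ and $S^2\times S^3\times S^2$ followed \cite{GFL1,GFL2,Ji,LX}. These constructions perturb non-negatively curved metrics with a flat plane at every point. One is led to ask what can prevent such a deformation.

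The classical answers are local and concern products. Berger \cite{Be} observed that the first variation of curvature has mean zero on the mixed planes, and Strake \cite{St} used the same principle on flat tori. Bourguignon, Deschamps and Sentenac \cite{BDS} excluded analytic deformations of products without Killing fields. Burago and Qiu proved local rigidity for such products of two-spheres (see \cite[\S1]{Ji}). The example of $S^2\times S^2$ shows that these obstructions can disappear along a path of non-negatively curved metrics. We exhibit an obstruction that cannot. The rest of Section~1 introduces the bundles on which it lives, and a class of metrics on them which we call \emph{rectangular}.

In Section~\ref{linear} we solve the linearized equations for a rectangular metric. The decisive point is the exactness of a small complex attached to each character of the torus (Lemma~\ref{exact}). It holds for $\CP^2\#\CP^2$ and fails for $S^2\times S^2$.

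The goal of Section~\ref{estimates} is to prove that a non-negatively curved metric close to a rectangular one is itself rectangular (Theorem~\ref{open}). The curvature inequality is used three times. It makes a family of surfaces almost flat, it makes the size of these surfaces almost constant over the base, and it makes a certain distribution almost integrable. Berger's averaging enters each time, and a Nash--Moser iteration removes the errors.

In Section~\ref{components} we show that the rectangular metrics form a union of connected components of the space of non-negatively curved metrics (Theorem~\ref{main}). They include all non-negatively curved metrics invariant under the fibrewise torus action (Proposition~\ref{invariant}). Thus the symmetry obstruction of Hsiang and Kleiner \cite{HK} for the fibre has a counterpart that outlasts the symmetry. Biquotients of the kind studied by Totaro \cite{To2} then give infinite families in every dimension $n\geq6$, $n\neq7$ (Theorem~\ref{families}). By \cite{BW} these manifolds carry metrics of positive Ricci curvature, that is, $\Ric_{n-1}>0$. Within our components not even $\Ric_{n-3}>0$ can be reached.

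Our results do not show that these manifolds admit no positively curved metric at all, since one might lie in another component. Finding a simply connected manifold with non-negative but no positive curvature remains an open problem.

\subsection{Curvature in terms of gradients}

We write $\sec(X,Y)=R(X,Y,Y,X)$ for orthonormal $X,Y$. The condition $\Ric_k>0$ at a point means that $\sum_{i=1}^k\sec(X,Y_i)>0$ for all orthonormal $X,Y_1,\dots,Y_k$ at that point. The space of smooth metrics with $\sec\geq0$ on a closed manifold $M$, with the $C^\infty$ topology, is denoted by $\mathcal R^{\geq0}(M)$.

We compute curvature with Mario's formula \cite{MMM}; see also \cite[Lemma~1.2]{LX}. If $X$ and $Y$ are gradient vector fields, then
\begin{equation}\label{mario}
\begin{split}
R(X,Y,Y,X)={}&\tfrac12XX|Y|^2+\tfrac12YY|X|^2-\tfrac12(XY+YX)\langle X,Y\rangle\\
&+\tfrac14\big|d\langle X,Y\rangle\big|^2-\tfrac14\big\langle d|X|^2,d|Y|^2\big\rangle-\tfrac34\big|[X,Y]\big|^2 .
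\end{split}
\end{equation}
For such fields we also have
\begin{equation}\label{bracket}
[X,Y]=2\nabla_XY-\nabla\langle X,Y\rangle .
\end{equation}

\subsection{Review of the bundles and their basic properties}

Let $T=\R^2/2\pi\Z^2$ and
\[
v_1=(1,1),\qquad v_2=(1,0),\qquad v_3=(1,-1),\qquad v_4=(0,1).
\]
Indices $e$ are taken modulo $4$. Each pair $v_e,v_{e+1}$ is a basis of $\Z^2$. Let $T^4\to T$ be the homomorphism sending the $e$-th circle factor to the circle generated by $v_e$. The torus $T^4$ acts coordinatewise on
\[
S^3\times S^3=\{z\in\C^4:\ |z_1|^2+|z_3|^2=|z_2|^2+|z_4|^2=1\}.
\]
The kernel of $T^4\to T$ acts freely, and the quotient is $\CP^2\#\CP^2$ \cite{To1}. For a principal $T$-bundle $P\to B$ over a closed connected manifold, put
\[
M_P=(P\times S^3\times S^3)/T^4=P\times_T(\CP^2\#\CP^2),\qquad \pi\colon M_P\to B,\qquad n=\dim B+4 .
\]

The \emph{facet} $M_e=\{z_e=0\}$ is fixed by the circle $v_e$. The \emph{corner} $B_e=M_e\cap M_{e+1}$ is a section of $\pi$. Let $Q=(\R/2\pi\Z)^2\times P$, and define
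\[
\Psi\colon Q\to M_P,\qquad \Psi(s,t,p)=[p;\ \sin t,\ \cos s,\ \cos t,\ \sin s].
\]
This map is a local diffeomorphism away from the zeros of $w=\sin2s\,\sin2t$, and it maps $[0,\frac\pi2]^2\times P$ onto $M_P$. The facets $M_1,\dots,M_4$ correspond to the sides $t=0$, $s=\frac\pi2$, $t=\frac\pi2$, $s=0$ of the square. We call the immersed surfaces $\Psi(\cdot,\cdot,p)$ \emph{sections}. The following functions and vector fields are smooth on $M_P$:
\[
u=\cos2s,\qquad v=\cos2t,\qquad U=\sin2s\,\partial_s,\qquad V=\sin2t\,\partial_t .
\]

Let $(s_e,t_e)$ be the vertex of the square corresponding to $B_e$. The complement $\Omega_e$ of $M_{e+2}\cup M_{e+3}$ is a bundle of polydiscs over $B_e$. It has complex fibre coordinates $z,z'$ with $|z|=|s-s_e|$ and $|z'|=|t-t_e|$, in which the sections are real planes through the origin. The interiors of the four compact sets $D_e=\{|z|,|z'|\leq 3\pi/8\}\subset\Omega_e$ cover $M_P$.

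\begin{df}
A metric on $M_P$ is \emph{standard} if $\nabla s=a\,\partial_s$ and $\nabla t=b\,\partial_t$ for constants $a,b>0$. Equivalently,
\[
g=a^{-1}ds^2+b^{-1}dt^2+g_{s,t}
\]
for a family of metrics $g_{s,t}$ on $P$. A metric on a closed manifold is \emph{rectangular} if it is isometric to a standard metric on some $M_P$.
\end{df}

No invariance of $g_{s,t}$ is required. The sections of a standard metric are flat and totally geodesic.

If $P$ has a $T$-invariant metric with $\sec\geq0$, then the quotient of its product with the round spheres is a standard metric on $M_P$. It has $\sec\geq0$ by O'Neill's formula.

\section{The Linearized Problem}\label{linear}

\subsection{Measuring the error}

In this section and the next, $M=M_P$ and $\bar g$ is a fixed standard metric with constants $\bar a,\bar b$. We consider triples $(g,a,b)$ that are $C^0$-close to $(\bar g,\bar a,\bar b)$. Let $\|\cdot\|_j$ denote the $C^j$ norm, and set
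\[
A_U=U+\frac{\nabla u}{2a},\qquad A_V=V+\frac{\nabla v}{2b},\qquad \eps=\|A_U\|_0+\|A_V\|_0 .
\]
We call $\eps$ the \emph{error} of the triple. It vanishes exactly when $g$ is standard with constants $a,b$.

An object $x$ constructed from the triple is \emph{tame} if, for some $r=r(n)$, one has $\|x\|_j\leq C_j(1+\|g\|_{j+r})$ for all $j$ whenever $\|g\|_r$ is bounded. All our constructions use finitely many derivatives, algebraic operations, flows, and linear operators with a finite loss of derivatives. They are therefore tame \cite{Ha}.

We write $x=O(\eps^p)$ if $x$ is tame and the following holds. For all $j$ and $\tau>0$ there is $K=K(j,\tau,n)$ such that $\|x\|_j\leq C\eps^{p-\tau}$, with $C$ depending on $g$ only through a bound for $\|g\|_K$. Two principles will be used constantly.

\smallskip\noindent\emph{Interpolation.} To prove that a tame object is $O(\eps^p)$, it suffices to prove the estimate in the $L^1$ norm. In particular $A_U,A_V=O(\eps)$.

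\smallskip\noindent\emph{Division.} For $\varphi\in C^\infty(Q)$, Hadamard's lemma gives $\|\varphi\|_j\leq C\|w\varphi\|_{j+2}$. Write $x=O_w(\eps^p)$ if $w^Nx$ extends smoothly to $Q$ and is $O(\eps^p)$, for some absolute constant $N$. Then
\begin{equation}\label{division}
x=O_w(\eps^p)\ \text{ and $x$ smooth on }Q\quad\Longrightarrow\quad x=O(\eps^p).
\end{equation}
For a smooth vector field $Y$ on $M$, the field $wY$ lifts smoothly to $Q$. Hence differentiation along $Y$ preserves the classes $O_w(\eps^p)$, and
\begin{equation}\label{descent}
\|\varphi\|_j\leq C\|\varphi\circ\Psi\|_{3j}\qquad\text{for }\varphi\in C^\infty(M).
\end{equation}

The field $A_U$ vanishes on $M_2\cup M_4$, and $A_V$ vanishes on $M_1\cup M_3$. Therefore
\[
A_1=\nabla s-a\,\partial_s=-\frac{aA_U}{\sin2s},\qquad A_2=\nabla t-b\,\partial_t=-\frac{bA_V}{\sin 2t}
\]
are smooth sections of $\Psi^*TM$, and they are $O(\eps)$. The functions
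\[
k_{11}=|\nabla s|^2-a,\qquad k_{12}=\langle\nabla s,\nabla t\rangle,\qquad k_{22}=|\nabla t|^2-b
\]
equal $\langle\nabla s,A_1\rangle$, $\langle\nabla t,A_1\rangle$ and $\langle\nabla t,A_2\rangle$. So they too are smooth on $Q$ and $O(\eps)$.

Let $h$ be the metric induced by $g$ on the sections, minus $a^{-1}ds^2+b^{-1}dt^2$. Expanding $|\nabla s-A_1|^2$ and the analogous products gives
\begin{equation}\label{hk}
a^2h_{11}=-k_{11}+O(\eps^2),\qquad ab\,h_{12}=-k_{12}+O(\eps^2),\qquad b^2h_{22}=-k_{22}+O(\eps^2).
\end{equation}

Below we will modify the triple by $O(\eps)$ and keep the original meaning of $\eps$. This is harmless, since all arguments use only that $A_U,A_V=O(\eps)$.

\subsection{One-forms along the sections}

For a $1$-form $\zeta$ on a linear space, write $(\sym\,\zeta)_{ij}=\frac12(\partial_i\zeta_j+\partial_j\zeta_i)$. In the $(s,t)$-plane the complexified kernel of $\sym$ is
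\[
\K=\operatorname{span}\{ds,\ dt,\ s\,dt-t\,ds\}.
\]
Let $\K_e^\pm\subset\K$ be the eigenspaces of the reflection in the $e$-th side of the square. Then $\dim\K_e^+=1$ and $\dim\K^-_e=2$. For a character $\chi\in\Z^2$ of $T$, put
\[
\K_e(\chi)=\begin{cases}\K_e^+&\text{if }\langle\chi,v_e\rangle=0,\\ \K_e^-&\text{if }\langle\chi,v_e\rangle=\pm1,\\ 0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{exact}
For $\chi\neq0$, the sequence
\[
\bigoplus_e\K_e(\chi)\cap\K_{e+1}(\chi)\longrightarrow\bigoplus_e\K_e(\chi)\longrightarrow\K,
\]
with maps $(\mu_e)\mapsto(\mu_e-\mu_{e-1})$ and $(c_e)\mapsto\sum c_e$, is exact.
\end{lemma}

\begin{proof}
If at most one $\K_e(\chi)$ is non-zero, the second map is injective. For $\chi=(m,l)$ the weights $\langle\chi,v_e\rangle$ are $(m+l,\,m,\,m-l,\,l)$. Up to sign, this leaves eight characters. We list them with the absolute values of their weights, up to a symmetry of the square, and with the dimensions of the first two terms.
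\[
\begin{array}{c|c|c|c}
\chi&\text{weights}&\text{first term}&\text{middle term}\\ \hline
(1,0),\ (0,1)&(1,1,1,0)&4&7\\
(1,\pm1)&(2,1,0,1)&2&5\\
(1,\pm2),\ (2,\pm1)&(1,1,2,3)&1&4
\end{array}
\]
Here we used that at a vertex the joint eigenspaces with signs $(+,-)$, $(-,+)$ and $(-,-)$ are lines.

In each row the second map is onto, because $\K_e^-+\K_{e'}^-=\K$ for $e\neq e'$. An element of the kernel of the first map has all $\mu_e$ equal. In the last two rows some $\mu_e$ must be zero. In the first row two of them are rotations about different vertices. So the first map is injective, and the dimension count gives exactness.
\end{proof}

\begin{rem}
For $S^2\times S^2$ one has $v_3=-v_1$ and $v_4=-v_2$, so there is a character with all weights $\pm1$. The dimensions are then $4$, $8$ and $3$, and the sequence is not exact. The resulting class shears the sections. This is the point at which our argument fails for $S^2\times S^2$, as it must by \cite{BH}.
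\end{rem}

\begin{prop}\label{forms}
Suppose that $\partial_t^2h_{11}+\partial_s^2h_{22}-2\partial_s\partial_th_{12}=O(\eps^2)$. Then there are a $1$-form $\zeta=O(\eps)$ on $M$ and functions $\ell_1,\ell_2=O(\eps)$ on $B$ such that, along the sections,
\[
\sym\,\zeta=h-\ell_1\,ds^2-\ell_2\,dt^2+O(\eps^2).
\]
\end{prop}

\begin{proof}
It suffices to construct $\zeta$ along the fibres of $\pi$.

\emph{Local solutions.} For a symmetric tensor $H$ on a convex neighbourhood of the origin in a linear space, consider the Ces\`aro--Volterra operator
\[
(\mathcal CH)_j(x)=H_{ij}(0)x^i+\int_0^1(1-\lambda)\,x^ix^l\,(2\partial_iH_{lj}-\partial_jH_{il})(\lambda x)\,d\lambda .
\]
It commutes with pull-back by linear maps. By Taylor's formula, $\eta-\mathcal C(\sym\,\eta)$ is the Killing form with the same value and exterior derivative at the origin as $\eta$.

Apply $\mathcal C$ on each fibre of $D_e\to B$ to $H=g-a^{-1}|dz|^2-b^{-1}|dz'|^2$, and call the result $\zeta_e$. The form $\alpha=H(x,\cdot)$ is a combination of $A_U^\flat$ and $A_V^\flat$ with smooth coefficients, so $\alpha=O(\eps)$. Moreover,
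\[
x^ix^l(2\partial_iH_{lj}-\partial_jH_{il})=2x^i\partial_i\alpha_j-\partial_j\big(\alpha(x)\big),
\]
and this expression vanishes to second order at the origin. Hence $\zeta_e=O(\eps)$.

On a section, $H$ restricts to $h$. Integrating the expression in the hypothesis twice in $t$, we find $h'=\varphi\,ds^2=O(\eps^2)$ such that $h-h'$ satisfies the Saint-Venant condition exactly. So $h-h'$ lies in the image of $\sym$, and along the sections
\[
h-\sym\,\zeta_e=h'-\sym\,\mathcal Ch'=O(\eps^2).
\]

\emph{Differences.} Let $\kappa_e=\zeta_e-\zeta_{e-1}$ on $D_e\cap D_{e-1}$. For $p\in P$, let $c_e(p)\in\K$ have the same value and exterior derivative as $\kappa_e$ at the midpoint of the $e$-th side of the section through $p$. By Taylor's formula again, $\kappa_e=c_e+O(\eps^2)$ along the sections. All four sets $D_e$ contain the centre of the square, so $\sum c_e=O(\eps^2)$.

At the midpoint of the side, the circle $v_e$ fixes the vector $\xi$ tangent to the side. It rotates the vector $\nu$ normal to the side with unit speed. Since $\kappa_e$ is smooth on $M$, the function $\kappa_e(\xi)$ on $P$ has weight $0$ under this circle, while $\kappa_e(\nu)$ and $d\kappa_e(\xi,\nu)$ have only the weights $\pm1$. In other words, the Fourier component $c_e^\chi$ takes values in $\K_e(\chi)$.

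\emph{Corrections.} Conversely, a function on $P$ of character $\chi$ with values in $\K_e(\chi)\cap\K_{e+1}(\chi)$ is the restriction of a smooth fibrewise $1$-form on $\Omega_e$. Locally over $B$ this form is a multiple of $dz$, $dz'$ or $z\,dz'-z'dz$, with $z$ or $z'$ possibly conjugated. By Lemma~\ref{exact}, we may subtract such forms from the $\zeta_e$, for finitely many $\chi$, so that for every $\chi\neq0$ the new $c^\chi_e$ are bounded by a constant times $\sum_e c_e^\chi$. The constant does not depend on $\chi$, as only finitely many configurations of subspaces occur.

For $\chi=0$, the components $c_1^0,c_3^0$ are multiples of $ds$ and $c_2^0,c_4^0$ are multiples of $dt$. Also $c_1^0+c_3^0$ and $c_2^0+c_4^0$ are $O(\eps^2)$. We remove these components, up to $O(\eps^2)$, by subtracting from $\zeta_e$ the smooth form
\[
\ell_1\,(s-s_e)\,ds+\ell_2\,(t-t_e)\,dt
\]
with suitable functions $\ell_1,\ell_2$ on $B$. This changes $\sym\,\zeta_e$ by $-\ell_1\,ds^2-\ell_2\,dt^2$.

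All corrections are $O(\eps)$ and can be taken real. By Parseval's identity and interpolation, the corrected $\zeta_e$ agree along the sections up to $O(\eps^2)$. A partition of unity gives $\zeta$.
\end{proof}

\subsection{Vector fields along the level sets}

Let $\mathcal E$ be the Euler field of a bundle of discs or polydiscs, and let $m_\lambda$ be fibrewise multiplication by $\lambda$. A vector field splits as $N=N_{-1}+N_0+N_+$, where $m_\lambda^*N_d=\lambda^dN_d$ and $m_\lambda^*N_+$ tends to zero at least linearly in $\lambda$. The operator
\[
GN=-N_{-1}+\int_0^1m_\lambda^*N_+\,\frac{d\lambda}\lambda
\]
loses finitely many derivatives, and
\begin{equation}\label{euler}
N-N_0=[\mathcal E,GN]=G[\mathcal E,N].
\end{equation}

In this subsection we change the fibre coordinates so that $|z|=\tan|s-s_e|$ and $|z'|=\tan|t-t_e|$. Then $\pm\frac12U$ and $\pm\frac12V$ are the Euler fields in $z$ and $z'$.

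A vector field $Z$ on $P$ induces a field $\hat Z=\Psi_*(0,0,Z)$ on the open square times $P$. It commutes with $U$ and $V$, and it extends smoothly over $M_e$ when $Z$ is invariant under the circle $v_e$. Throughout, $\delta$ denotes a power of $\eps$.

\begin{lemma}\label{induced}
Let $D$ be one of the sets $D_e$, $D_{e-1}\cap D_e$ or $M$. Let $N$ be a vector field on $D$ with $[U,N],[V,N],Nu,Nv=O(\delta)$. Then $N=\hat Z+O(\delta)$, where $Z$ is invariant under the circles of all facets meeting $D$.
\end{lemma}

\begin{proof}
On $D_e$, equation \eqref{euler} gives $N=N_0+O(\delta)$. The linear field $N_0$ preserves $|z|^2$ and $|z'|^2$ up to $O(\delta)$. So it is $O(\delta)$-close to a linear field that preserves them exactly, and such a field is induced by a $T$-invariant field on $P$.

On $M$, the four fields obtained in this way agree up to $O(\delta)$ over the centre of the square, so any one of them will do.

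On $D_{e-1}\cap D_e$, use the Euler field normal to $M_e$. The first argument gives the claim over the midline perpendicular to the $e$-th side. The other one of $U,V$ has no zeros on this set, and its flow transports the estimate to the whole set.
\end{proof}

\begin{prop}\label{fields}
Let $\delta=\eps^p$ with $1<p\leq2$. Suppose that $k_{ij}=O(\delta)$ and $[\nabla u,\nabla v]=O(\delta)$. Then there is a vector field $N=O(\eps)$ on $M$ such that
\[
A_U+[U,N],\quad A_V+[V,N],\quad Nu,\quad Nv\ =\ O(\delta).
\]
\end{prop}

\begin{proof}
The hypotheses imply that $A_Uu$, $A_Uv$, $A_Vu$, $A_Vv$ and $[U,A_V]-[V,A_U]$ are $O(\delta)$.

We first work on $D_4$, where $\mathcal E=\frac12(U+V)$. The other corners differ only by signs. The field $A_U$ vanishes on $\{z=0\}$. So its part of degree zero is vertical and linear in $z$, given by a $zz$-block and a $z'z$-block. The first block is symmetric, since it comes from the inverse metric at the corner. Hence the two blocks are determined by the quadratic terms of $A_U|z|^2$ and $A_U|z'|^2$. It follows that $(A_U)_0=O(\delta)$, and likewise $(A_V)_0=O(\delta)$.

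Put $N_4=-\frac12G(A_U+A_V)$. The formula for $G$ shows that $N_4|z|^2$ and $N_4|z'|^2$ are $O(\delta)$. Let $B_U=A_U+[U,N_4]$ and $B_V=A_V+[V,N_4]$. By \eqref{euler} and $[U,V]=0$,
\[
B_U+B_V=O(\delta),\qquad [U,B_V]-[V,B_U]=O(\delta).
\]
Thus $[\mathcal E,B_U]=O(\delta)$. Since $(B_U)_0=(A_U)_0$, equation \eqref{euler} gives $B_U=O(\delta)$, and then $B_V=O(\delta)$. So we have a solution $N_e$ on each $D_e$.

By Lemma~\ref{induced}, $N_e-N_{e-1}=\hat Z_e+O(\delta)$ with $Z_e$ invariant under $v_e$. Over the centre of the square, $\sum Z_e=O(\delta)$. No two of the $v_e$ are parallel, so each non-trivial character of $T$ occurs in at most one $Z_e$. Therefore $Z_e$ differs from its $T$-average $Z_e^0$ by $O(\delta)$.

For $e=1,2,3$, subtract from $N_e$ the field induced by $Z_1^0+\dots+Z_e^0$. The local solutions now agree up to $O(\delta)$, and a partition of unity gives $N$.
\end{proof}

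\section{Curvature Estimates and the Rectangular Condition}\label{estimates}

The aim of this section is the following stability statement.

\begin{theorem}\label{open}
There is an integer $J=J(n)$ with the following property. Every standard metric $\bar g$ on $M_P$ has a $C^J$-neighbourhood in which each smooth metric with $\sec\geq0$ is the pull-back of a standard metric by a diffeomorphism of $M_P$.
\end{theorem}

From now on $\sec_g\geq0$. The next three propositions turn this inequality into the hypotheses of Section~\ref{linear}. Put $W=[\nabla s,\nabla t]$, so that $W=O_w(\eps)$, and let
\[
\Lambda=\tfrac12a^2\partial_s^2k_{22}+\tfrac12b^2\partial_t^2k_{11}-ab\,\partial_s\partial_tk_{12}.
\]
The function $\Lambda$ has mean zero on $Q$. If $k_{ij}=O(\eps^p)$ with $p\geq1$, then \eqref{mario} reads
\begin{equation}\label{st}
R(\nabla s,\nabla t,\nabla t,\nabla s)-\Lambda=-\tfrac34|W|^2+O_w(\eps^{1+p}).
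\end{equation}
The left side is smooth on $Q$, so it is $O(\eps^2)$ by \eqref{division}.

\begin{prop}\label{step1}
After pulling $g$ back by the time-one flow of a vector field of size $O(\eps)$, there are functions $\lambda_1,\lambda_2=O(\eps)$ on $B$ such that
\[
k_{11}=\lambda_1+O(\eps^2),\qquad k_{12}=O(\eps^2),\qquad k_{22}=\lambda_2+O(\eps^2).
\]
\end{prop}

\begin{proof}
By \eqref{st} and $\sec\geq0$, the function $\Lambda$ is bounded below by a term $O(\eps^2)$. Its mean is zero, so its $L^1$ norm has the same size, and $\Lambda=O(\eps^2)$. By \eqref{hk}, Proposition~\ref{forms} applies and gives a form $\zeta$.

By Koszul's formula the fields $\nabla_{\partial_s}\partial_s$, $\nabla_{\partial_s}\partial_t$ and $\nabla_{\partial_t}\partial_t$ are $O_w(\eps)$. They are smooth along $\Psi$, hence $O(\eps)$. For $Z=-\frac12\zeta^\sharp$ we therefore have $L_Zg=-\sym\,\zeta+O(\eps^2)$ along the sections. The pull-back of $g$ by the flow of $Z$ is $g+L_Zg+O(\eps^2)$, so its tensor $h$ is $\ell_1\,ds^2+\ell_2\,dt^2+O(\eps^2)$. Now use \eqref{hk} again.
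\end{proof}

The functions $\lambda_i$ record how the size of the sections varies over the base. Smoothness along the facets says nothing about them. We control them using the planes that mix a section with a direction of $B$.

\begin{prop}\label{step2}
Suppose the conclusion of Proposition~\ref{step1} holds. Then:
\begin{enumerate}
\item[a)] for $f\in C^\infty(B)$, the gradient $Y$ of $f\circ\pi$ satisfies $\nabla_{\partial_s}Y,\nabla_{\partial_t}Y=O(\eps^{1/2})$, and $Y=\hat Y+O(\eps^{1/2})$ with $\hat Y$ induced by a $T$-invariant field on $P$;
\item[b)] $\lambda_1$ and $\lambda_2$ differ from their mean values by $O(\eps^{3/2})$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $X=\nabla s$, $c=\langle X,Y\rangle$ and $Z=2\nabla_XY$. Both $c$ and $Z$ are smooth on $Q$, and $c=df(A_1)=O(\eps)$. We have $X|Y|^2=\langle Z,Y\rangle$. So \eqref{mario} and \eqref{bracket} give
\begin{equation}\label{mixed}
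\begin{split}
R(X,Y,Y,X)={}&\tfrac12X\langle Z,Y\rangle+\tfrac12YYk_{11}-\tfrac12(XY+YX)c\\
&+\tfrac14|dc|^2-\tfrac14\big\langle dk_{11},d|Y|^2\big\rangle-\tfrac34|Z-\nabla c|^2 .
\end{split}
\end{equation}

a) Equation \eqref{mixed} implies
\[
R(X,Y,Y,X)=\tfrac a2\,\partial_s\langle Z,Y\rangle-\tfrac34|Z|^2+O_w(\eps).
\]
The displayed terms are smooth on $Q$, so the remainder is $O(\eps)$ by \eqref{division}. Integrating over $Q$ and using $\sec\geq0$, we get $Z=O(\eps^{1/2})$. The same argument applies to $t$.

Next, $Yu=2a\,df(A_U)=O(\eps)$. By \eqref{bracket},
\[
[\nabla u,Y]=-2\sin2s\,Z-\nabla(Yu)=O(\eps^{1/2}),
\]
so $[U,Y]=O(\eps^{1/2})$. The same holds for $v$ and $V$, and Lemma~\ref{induced} gives $\hat Y$.

b) We insert a) into \eqref{mixed}. The field $\hat Y$ is smooth on $Q$ and commutes with $\partial_s$, so
\[
(XY+YX)c=2a\,\partial_s\hat Yc+O_w(\eps^{3/2}).
\]
Using also $Z=O(\eps^{1/2})$ and $k_{11}=\lambda_1+O(\eps^2)$, we obtain
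\[
R(X,Y,Y,X)=\partial_s\Big(\tfrac a2\langle Z,Y\rangle-a\hat Yc\Big)-\tfrac34|Z|^2+\tfrac12YY\lambda_1-\tfrac14\big\langle d\lambda_1,d|Y|^2\big\rangle+O_w(\eps^{3/2}).
\]
Again the remainder is smooth, hence $O(\eps^{3/2})$.

Average this identity over the fibres of $Q\to B$, and sum over finitely many functions $f$ whose differentials span $T^*B$. The result is
\[
\mathcal L\lambda_1\geq O(\eps^{3/2}),
\]
where $\mathcal L$ is a uniformly elliptic second order operator on $B$ with tame coefficients and no zeroth order term. The function $\max\lambda_1-\lambda_1$ is non-negative, has a zero, and is a supersolution up to $O(\eps^{3/2})$. Apply the weak Harnack inequality \cite[Theorem~8.18]{GT} along chains of balls in the connected manifold $B$. It bounds the $L^1$ norm of this function by $O(\eps^{3/2})$, and interpolation gives the claim. The argument for $\lambda_2$ is the same.
\end{proof}

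\begin{rem}
For $\eps=0$, part a) is an instance of the rigidity of bounded dual Jacobi fields in non-negative curvature; compare \cite{Wi,VZ}.
\end{rem}

\begin{prop}\label{step3}
There is an absolute constant $\gamma_0\in(0,\frac12]$ such that $k_{ij}=O(\eps^{3/2})$ implies $[\nabla u,\nabla v]=O(\eps^{1+\gamma_0})$.
\end{prop}

\begin{proof}
The left side of \eqref{st} is $O(\eps^2)$ and has non-negative integral over $Q$. The set $\{|w|<\rho\}$ has measure at most $C\rho^{1/2}$. On its complement we use the right side of \eqref{st} with $p=\frac32$. For an absolute constant $N$ this gives
\[
\int_{\{|w|\geq\rho\}}|W|^2\leq C\eps^{2-\tau}\big(\rho^{1/2}+\rho^{-N}\eps^{1/2}\big).
\]
Now $[\nabla u,\nabla v]=4wW+O(\eps^{3/2})$, and also $[\nabla u,\nabla v]=O(\eps)$. Hence the same bound holds for $\int_Q|[\nabla u,\nabla v]|^2$. Take $\rho=\eps^{1/(2N+1)}$ and $\gamma_0=1/(8N+4)$, and interpolate.
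\end{proof}

For a small vector field $\xi$, let $\exp\xi$ be the map $x\mapsto\exp^{\bar g}_x\xi(x)$.

\begin{prop}\label{improve}
There are $K,r,\gamma>0$ depending only on $n$, and $\eta>0$, with the following property. Suppose that $\sec_g\geq0$ and $\|g-\bar g\|_K+|a-\bar a|+|b-\bar b|\leq\eta$. Then there are $\xi,a',b'$ with
\[
\|\xi\|_0+|a'-a|+|b'-b|\leq\eps^{1/2},\qquad \|\xi\|_j\leq C_j(1+\|g\|_{j+r})\quad\text{for all }j,
\]
such that the error of $((\exp\xi)^*g,a',b')$ is at most $\eps^{1+\gamma}$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{step1}, and add the means of $\lambda_1,\lambda_2$ to $a,b$. By Proposition~\ref{step2}, the new triple has $k_{ij}=O(\eps^{3/2})$. By Proposition~\ref{step3}, we can then apply Proposition~\ref{fields} with $\delta=\eps^{1+\gamma_0}$ and obtain a field $N$.

Pulling the metric back by the time-one flow of $N$ replaces $\nabla u$ by $\nabla u+[N,\nabla u]-\nabla(Nu)+O(\eps^2)$. So it replaces $A_U$ by
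\[
A_U+[U,N]-\frac1{2a}\nabla(Nu)+O(\eps^2)=O(\eps^{1+\gamma_0}),
\]
and similarly for $A_V$. The composition of the two flows is $\exp\xi$ with $\xi=O(\eps)$. Put $\gamma=\gamma_0/2$, take $K$ large, and take $\eta$ small enough to absorb the constants.
\end{proof}

We can now prove the theorem, by Moser's iteration scheme.

\begin{proof}[Proof of Theorem~\ref{open}]
Choose smoothing operators $S_\theta$ with
\[
\|S_\theta\xi\|_{j+i}\leq C\theta^i\|\xi\|_j,\qquad \|\xi-S_\theta\xi\|_j\leq C\theta^{-i}\|\xi\|_{j+i}.
\]
Put $\sigma=\gamma/(4r+4)$, and fix $J$ with $\sigma(J-r-1)\geq3+\gamma$ and $J-r\geq6(K+2)$. For small $\delta_0>0$, let $\delta_m=\delta_0^{(1+\gamma/2)^m}$ and $\theta_m=\delta_m^{-\sigma}$.

Start with $(g_0,a_0,b_0)=(g,\bar a,\bar b)$, where $g$ is sufficiently $C^J$-close to $\bar g$. Given $(g_m,a_m,b_m)$, let $\xi_m,a_{m+1},b_{m+1}$ be the output of Proposition~\ref{improve}, and set
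\[
g_{m+1}=(\exp S_{\theta_m}\xi_m)^*g_m .
\]
All these metrics are isometric to $g$, so they have $\sec\geq0$. We claim that Proposition~\ref{improve} remains applicable, and that the errors $\eps_m$ and the metrics satisfy
\[
\eps_m\leq\delta_m,\qquad \|g_m\|_J\leq\delta_m^{-1}.
\]

Assume this up to $m$. The tame estimate for compositions gives, for $j\geq r$,
\begin{equation}\label{growth}
\|g_{m+1}\|_j\leq C_j\,\theta_m^{r+1}(1+\|g_m\|_j)=C_j\,\delta_m^{-\gamma/4}(1+\|g_m\|_j).
\end{equation}
Also,
\[
\eps_{m+1}\leq\delta_m^{1+\gamma}+C\|\xi_m-S_{\theta_m}\xi_m\|_1\leq\delta_m^{1+\gamma}+C\theta_m^{-(J-r-1)}\delta_m^{-1}.
\]
For small $\delta_0$, both bounds follow for $m+1$.

Interpolating between $\|\xi_m\|_0\leq\delta_m^{1/2}$ and $\|\xi_m\|_{J-r}\leq C\delta_m^{-1}$ gives $\|\xi_m\|_{K+2}\leq C\delta_m^{1/4}$. Hence the composed diffeomorphisms stay $C^{K+1}$-close to the identity and converge. The constants $a_m,b_m$ also converge, and stay close to $\bar a,\bar b$. This keeps the triples in the range of Proposition~\ref{improve} and proves the claim.

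Finally, \eqref{growth} implies $\|g_m\|_j\leq C_j'\delta_m^{-1}$ for every $j$. The same interpolation then gives $\|\xi_m\|_j\leq C_j''\delta_m^{1/4}$ for every $j$. So the limit diffeomorphism is smooth, and it pulls $g$ back to a metric with error zero.
\end{proof}

\section{Components of Non-Negatively Curved Metrics}\label{components}

\subsection{Rigidity under deformation}

\begin{theorem}\label{main}
Let $M^n$ be a closed connected manifold. The rectangular metrics with $\sec\geq0$ form an open and closed subset of $\mathcal R^{\geq0}(M)$. Each of them has the following properties.
\begin{enumerate}
\item[a)] Every tangent space contains a plane $\Pi$ and a subspace $H\supset\Pi$ of codimension two such that $R(X,Y,Y,X)=0$ for all $X\in\Pi$ and $Y\in H$. In particular, $\Ric_{n-3}>0$ holds at no point.
\item[b)] It has a $C^J$-neighbourhood that contains no metric of positive sectional curvature.
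\end{enumerate}
\end{theorem}

We first record what non-negative curvature means for a standard metric.

\begin{lemma}\label{structure}
Let $g$ be a standard metric on $M_P$ with $\sec\geq0$. Then $\pi$ is a Riemannian submersion onto a metric $g_B$. Each corner $B_e$ is totally geodesic, horizontal and isometric to $(B,g_B)$. The splitting of its normal bundle into two complex lines is parallel, as are their complex structures. Moreover, part a) of Theorem~\ref{main} holds.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{step2}\,a) with $\eps=0$. Each gradient $Y=\nabla(f\circ\pi)$ is induced by a $T$-invariant field on $P$ and is parallel along the sections. So $\langle Y,Y'\rangle$ is a function on $B$ for any two such gradients, and $\pi$ is a Riemannian submersion. The fields $Y$ are tangent to the corners, which are therefore horizontal.

Since $Y$ commutes with $\partial_s$ and $\partial_t$, we have $\nabla_Y\partial_s=\nabla_Y\partial_t=0$ along $\Psi$. At a corner, the vectors $\partial_s$ and $\partial_t$ of the various sections sweep out the circles in the two normal lines. This gives the statements about $B_e$.

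Let $\Pi=\operatorname{span}\{\partial_s,\partial_t\}$, and let $H$ be the sum of $\Pi$ and the horizontal space of $\pi$. Let $X$ be a constant combination of $\partial_s$ and $\partial_t$. If $Y$ is another such combination, or a gradient as above, then every term in \eqref{mario} vanishes. The quadratic form $R(X,\cdot,\cdot,X)$ is non-negative, so it vanishes on all of $H$. By continuity this also holds on the facets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Openness is Theorem~\ref{open}, and a) is in Lemma~\ref{structure}. Together they give b), since a positively curved metric has $\sec\geq0$ and no flat plane.

It remains to prove closedness. Let $g_j\to g$ in $\mathcal R^{\geq0}(M)$. Let $F_j\colon M_{P_j}\to M$ be diffeomorphisms such that $F_j^*g_j$ is standard with constants $a_j,b_j$. Put $N_j=F_j(B_4)$.

The side lengths $\pi/(2\sqrt{a_j})$ and $\pi/(2\sqrt{b_j})$ of the rectangle are at most the diameter of $M$. They are also focal distances of the totally geodesic submanifold $N_j$, because the circles $v_2$ and $v_3$ collapse at the far sides. As the curvature is uniformly bounded, they are bounded away from zero. So we may assume that $a_j\to a>0$ and $b_j\to b>0$.

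The normal exponential map of $N_j$ is injective on the polydisc bundle with these radii. Thus the $N_j$ are connected, totally geodesic, and have tubular neighbourhoods of uniform size. A subsequence converges smoothly, with multiplicity one, to a closed connected submanifold. The parallel structures on the normal bundles from Lemma~\ref{structure} converge as well.

We may therefore identify all $P_j$ with one principal bundle $P$, in such a way that the normal frames $(E_j,E_j')=(F_{j*}\partial_s,F_{j*}\partial_t)$ at $(s,t)=(0,0)$ converge smoothly as maps on $P$. Straight lines in the sections are geodesics, so
\[
F_j\Psi(s,t,p)=\exp^{g_j}\big(sE_j(p)+tE'_j(p)\big).
\]
These maps converge smoothly on $Q$. By \eqref{descent}, the $F_j$ converge smoothly to a map $F\colon M_P\to M$.

At every corner, $F_j^*g_j$ is the orthogonal sum of the base metric and $a_j^{-1}|dz|^2+b_j^{-1}|dz'|^2$. The base metrics converge to a metric, as one sees at $B_4$. So $dF$ is invertible along all four corners.

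On $\Omega_e$ the map $F_j$ is a normal exponential map without focal points. The absence of focal points on an open interval passes to the limit, since a focal point would produce a negative direction of the index form. Hence $F$ is a local diffeomorphism. It is a covering homotopic to the diffeomorphisms $F_j$, so it is a diffeomorphism. The metric $F^*g$ has error zero for the constants $a,b$, and $g$ is rectangular.
\end{proof}

\subsection{The invariant case}

The torus $T$ acts on $M_P$ along the fibres of $\pi$. Theorem~\ref{main} applies to every non-negatively curved metric with this symmetry.

\begin{prop}\label{invariant}
Every $T$-invariant metric on $M_P$ with $\sec\geq0$ is rectangular.
\end{prop}

\begin{proof}
The slice representations are polar, so $M_P/T=B\times[0,\frac\pi2]^2$ is a Riemannian orbifold \cite{LT}. It is the quotient of a non-negatively curved manifold $B\times(\R/\pi\Z)^2$ by the two reflections $s\mapsto-s$ and $t\mapsto-t$.

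By Bochner's theorem, the harmonic representatives of $[ds]$ and $[dt]$ are parallel. Each is odd under one reflection and even under the other. So they are orthogonal, and their primitives $s',t'$ map the orbit space onto $[0,\frac\pi2]^2$, sending each facet to the corresponding side.

The gradients of $s'$ and $t'$ span flat planes in the orbit space. By O'Neill's formula their horizontal lifts commute, and so they span flat totally geodesic surfaces in $M_P$. Following these surfaces from the corner $B_4$ identifies the bundles of adapted normal frames of the four corners, equivariantly, with $P$.

The radial geodesics in these surfaces minimize the distance to the corner up to the boundary of the square. Hence each normal exponential map is a diffeomorphism from a bundle of open polydiscs onto $\Omega_e$. The four maps fit together to a diffeomorphism of $M_P$, which pulls the metric back to a standard one.
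\end{proof}

\subsection{Some infinite families}

\begin{theorem}\label{families}
Let $n\geq6$, $n\neq7$. There are closed simply connected $n$-manifolds $M$ of infinitely many rational homotopy types for which $\mathcal R^{\geq0}(M)$ has a non-empty connected component $\mathcal C$ with the following properties.
\begin{enumerate}
\item[a)] No metric in $\mathcal C$ has $\Ric_{n-3}>0$, and hence positive sectional curvature, at any point.
\item[b)] No metric in $\mathcal C$ is a $C^J$-limit of positively curved metrics.
\end{enumerate}
In dimension $7$, the manifold $(\CP^2\#\CP^2)\times S^3$ has such a component.
\end{theorem}

\begin{proof}
For $c=(c_1,c_2)\in\Z^2$, let $P_c=(S^3\times T)/S^1\to S^2$ be the principal $T$-bundle with Euler class $c$. It has an invariant metric with $\sec\geq0$. The $6$-manifold $M_c=M_{P_c}$ is simply connected. Its products with spheres are again of the form $M_P$, and so is $(\CP^2\#\CP^2)\times S^3$. All of these carry standard metrics with $\sec\geq0$. By Theorem~\ref{main}, the components of these metrics satisfy a) and b). It remains to distinguish the manifolds.

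The cohomology of $M_c$ is generated by the class $x$ from $S^2$ and the classes $x_e$ dual to the facets \cite{DJ}. With a suitable sign convention for $c$, the relations are
\[
x^2=x_1x_3=x_2x_4=0,\qquad x_1+x_2+x_3=c_1x,\qquad x_1-x_3+x_4=c_2x .
\]
Put $y=x_1$, $z=x_3$, $\alpha=c_1+c_2$ and $\beta=c_2-c_1$. The relations become
\[
x^2=0,\qquad yz=0,\qquad y^2-z^2=x(\alpha y+\beta z).
\]
Normalizing $xy^2=xz^2=1$, we find $y^3=\alpha$ and $z^3=-\beta$.

The pairing $(\omega,\omega')\mapsto x\omega\omega'$ is definite on $H^2/\langle x\rangle$. So the rational classes of square zero are exactly the multiples of $x$. Over $\mathbb Q(i)$, the isotropic lines of this pairing are spanned by $y\pm iz$. For every scalar $\lambda$,
\[
(y+iz+\lambda x)^3=\alpha+i\beta=(1-i)(c_1+ic_2).
\]
Hence, for $c\neq0$, the rational cohomology ring determines the number $(1-i)(c_1+ic_2)$ up to conjugation, rational factors and cubes in $\mathbb Q(i)$.

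Choose $c$ with $c_1^2+c_2^2=p$, a prime congruent to $1$ modulo $4$. For a split prime, compare the valuations of this number at the two Gaussian primes above it. They differ modulo $3$ only for the prime $p$. So different primes give different rational homotopy types.

For $n\geq9$, the ring $H^*(M_c)$ is the subring of $H^*(M_c\times S^{n-6})$ generated in degree two. For $n=8$, the classes of square zero in $H^2(M_c\times S^2;\mathbb Q)$ form two lines, and the quotient by one of them is $H^*(M_c;\mathbb Q)$. In both cases infinitely many rational homotopy types occur.
\end{proof}

\begin{rem}
The starting metrics in the proof are quotients of products of round spheres and tori, so they are strongly non-negatively curved \cite{BM}. In particular, strongly non-negative curvature on a simply connected manifold need not be deformable to strongly positive curvature, even through metrics that merely have $\sec\geq0$.
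\end{rem}

\end{document}
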